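\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\rK}{\widetilde{\mathcal K}}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[Free $p$-adic actions and dimension]{Free $p$-adic actions on the Menger curve: applications to the dimension of quotient spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct a free action of the group $\Z_p$ of $p$-adic integers on the Menger curve whose orbit space is strongly infinite-dimensional. This answers the old question of whether a $p$-adic action can raise dimension to infinity. We then determine the finite-dimensional second countable locally compact groups $G$ for which the formula $\dim X=\dim X/G+\dim G$ holds for all free proper actions on locally compact separable metrizable spaces. They are exactly the groups without infinite pro-$p$ subgroups. Every other such group has a finite-dimensional free proper $G$-space with an infinite-dimensional orbit space.
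\end{abstract}

\maketitle

\section{Introduction}

Let a locally compact group $G$ act freely and properly, in the sense of Palais \cite{pal61}, on a locally compact separable metrizable space $X$. If $G$ is a Lie group, then the orbit map is a locally trivial bundle, and therefore
\begin{equation}\label{hur}
\dim X=\dim X/G+\dim G.
\end{equation}
The same formula holds for any $G$ when $X$ is a locally compact group on which its closed subgroup $G$ acts by translations \cite{skl}. Using proper actions, Antonyan \cite{ant10,ant11} proved the inequality $\dim X\le \dim X/G+\dim G$ for a locally compact subgroup $G$ of an arbitrary topological group $X$. His proof rests on Filippov's inequality for actions of compact groups \cite{fil}.

The present paper concerns the opposite inequality. It has been known since Kolmogorov \cite{kol} that the orbit map of a compact zero-dimensional group can raise dimension. Because of the Hilbert--Smith conjecture, the case that has attracted most attention is the group $\Z_p$ of $p$-adic integers. Yang \cite{yang} and Bredon, Raymond and Williams \cite{brw} showed that its orbit maps raise the integral cohomological dimension by at most $3$. Raymond and Williams \cite{rw} constructed actions that raise dimension by $2$. Thus the orbit space of a $\Z_p$-action on an $n$-dimensional compactum either has dimension at most $n+3$ or is infinite-dimensional. These results left the following question (see \cite{dw,lev}).

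\begin{problem}\label{P1}
Can $\Z_p$ act on a finite-dimensional compactum with an infinite-dimensional orbit space? Can such an action be free?
\end{problem}

Dranishnikov and West \cite{dw} constructed actions of the product $(\Z/p)^\infty$ on two-dimensional compacta with orbit spaces of arbitrarily large, and also of infinite, dimension. For $\Z_p$ the cohomological bound excludes large finite dimensions, and to our knowledge Problem~\ref{P1} has remained open. A proof of the Hilbert--Smith conjecture was recently announced in \cite{oai}. It concerns actions on manifolds and is not used here.

Our key result answers both parts of the problem affirmatively.

\begin{theorem}\label{T1}
For every prime $p$ there is a free action of $\Z_p$ on the Menger curve whose orbit space is strongly infinite-dimensional.
\end{theorem}

Dimension one is the least possible, since orbit spaces of compact groups acting on zero-dimensional compacta are zero-dimensional. In the other direction we prove the following.

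\begin{theorem}\label{T2}
Let $N$ be a metrizable profinite group all of whose Sylow subgroups are finite. Then $\dim Z/N=\dim Z$ for every locally compact separable metrizable $N$-space $Z$.
\end{theorem}

An example of such a group is the product of the groups $\Z/p$ over all primes $p$. The two theorems lead to an exact description of the range of validity of \eqref{hur}.

\begin{theorem}\label{T3}
Let $G$ be a finite-dimensional second countable locally compact group, and let $X$ range over the nonempty locally compact separable metrizable proper $G$-spaces. The following conditions are equivalent:
\begin{enumerate}
\item for every prime $p$, the group $G$ has no infinite pro-$p$ subgroup;
\item $\dim X=\dim X/G+\dim G$ whenever the action is free;
\item $\dim X/G\le\dim X$ for all $X$;
\item $\dim X/G<\infty$ whenever the action is free and $\dim X<\infty$.
\end{enumerate}
\end{theorem}

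So if formula \eqref{hur} fails for a group $G$ at all, then it fails by an infinite amount. The construction gives more precise information for groups such as $\mathbb Q_p$, $SL_m(\mathbb Q_p)$ with $m\ge2$, and the $p$-adic solenoid.

\begin{corollary}\label{C1}
If a group $G$ as in Theorem~\ref{T3} contains $\Z_p$, then it acts freely and properly on a locally compact separable metrizable space of dimension at most $\dim G+1$ with a strongly infinite-dimensional compact orbit space.
\end{corollary}

\begin{remark}
By \cite{yang,brw}, the orbit space in Theorem~\ref{T1} has finite cohomological dimension. The first infinite-dimensional compacta with this property were built by Dranishnikov \cite{dra}; see also \cite{dyw}. From his work we take the plan of solving extension problems one at a time in an inverse sequence, while keeping a class in mod~$p$ $K$-theory alive. The new ingredient is Proposition~\ref{key}. It shows that an extension problem on a free $\Z/p^k$-space can be solved, after enlarging the cyclic group, without losing any mod~$p$ $K$-theory of the orbit space. A related phenomenon is the failure of hyperdescent for $\Z_p$, in an example attributed to Wieland in \cite{cm}.
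\end{remark}

\begin{remark}
The $G$-spaces constructed here are not topological groups. We do not decide whether a finite-dimensional topological group can have an infinite-dimensional quotient by a compact subgroup.
\end{remark}

Section~2 lists the known results that we use, and Section~3 contains the proofs.

\section{Preliminaries}

Except for CW complexes and loop spaces that serve as targets of maps, all spaces are locally compact, separable and metrizable. We write $U^+$ for the one-point compactification of $U$, pointed at the added point, and $\Sp^n$ for the unit sphere in $\R^{n+1}$. For proper actions, slices and twisted products $G\times_H S$ we refer to \cite{pal60,pal61}.

\smallskip

We need the following facts of dimension theory (see \cite{eng} for (D1)--(D3)), as well as the countable sum theorem and Borsuk's homotopy extension theorem.

\begin{itemize}
\item[(D1)] A compactum $X$ has $\dim X\le n$ if and only if every map from a closed subset of $X$ to $\Sp^n$ extends over $X$. In this case every map from $X$ to an $n$-connected CW complex is null-homotopic.
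\item[(D2)] If $X\to Y$ is a closed map with fibers of dimension at most $d$, then $\dim X\le\dim Y+d$.
\item[(D3)] An open surjection with countable fibers between locally compact separable metrizable spaces preserves dimension.
\item[(D4)] If $B$ is a finite-dimensional compactum and $\check H^{n+1}_c(U;\Z)=0$ for all open $U\subset B$, then $\dim B\le n$ (Alexandroff; see \cite{wal}).
\item[(D5)] $\dim(V\times\R^d)=\dim V+d$ for nonempty $V$ \cite{mor}, and $\dim S/H\le\dim S$ for an action of a compact Lie group $H$ \cite[\S1.7]{pal60}.
\end{itemize}

A compactum is \emph{strongly infinite-dimensional} if it contains a sequence of pairs $(A_i,B_i)$ of disjoint closed sets with the following property: any continuous functions $u_i$ with values in $[-1,1]$, equal to $-1$ on $A_i$ and to $1$ on $B_i$, have a common zero.

The Menger curve is the only one-dimensional Peano continuum in which any two paths can be uniformly approximated by paths with disjoint images \cite{bes}.

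\smallskip

Fix a prime $p$ and let $\Theta=\Sp^1\cup_p e^2$ be the Moore space. For a finite abelian group $G$, a pointed compact $G$-space $Z$ and a locally compact $G$-space $U$, put
$$\rK_G(Z)=\widetilde K^*_G(Z\wedge\Theta),\qquad \K_G(U)=\rK_G(U^+).$$
Here $K_G^*$ is the $\Z/2$-graded equivariant complex $K$-theory. We omit $G$ when it is trivial. These groups are modules over the representation ring $R(G)$, and the cofiber sequence of $\Theta$ shows that
\begin{equation}\label{p2}
p^2\,\rK_G(Z)=0 .
\end{equation}
Note also that $\rK(\Sp^r)\ne0$. We use the following standard properties (see \cite{seg}).

\begin{itemize}
\item[(K1)] $\K_G$ is contravariant for proper $G$-maps and turns inverse limits of compacta into direct limits. For an open invariant $U'\subset U$ there is a natural long exact sequence relating $\K_G(U')$, $\K_G(U)$ and $\K_G(U\setminus U')$.
\item[(K2)] If the action is free, then $\K_G(U)=\K(U/G)$. For $H\subset G$ and an $H$-space $V$, restriction is an $R(G)$-linear isomorphism $\K_G(G\times_HV)\cong\K_H(V)$.
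\item[(K3)] Induction of vector bundles gives maps $\Ind_H^G:\rK_H(Z)\to\rK_G(Z)$, natural in the $G$-space $Z$. They satisfy $\lambda\cdot\Ind_H^Ga=\Ind_H^G(\lambda|_H\cdot a)$ for $\lambda\in R(G)$.
\item[(K4)] For a sum $W=\bigoplus L_i$ of complex characters put $e(W)=\prod(1-L_i)$. By the Thom isomorphism, the map $\rK_G(Z\wedge W^+)\to\rK_G(Z)$ induced by the zero section has image $e(W)\rK_G(Z)$. Hence the kernel of $\K_G(U)\to\K_G(U\times S(W))$ is $e(W)\K_G(U)$, where $S(W)$ is the unit sphere.
\item[(K5)] Suppose that a subgroup $M\subset G$ acts trivially on $U$. Passing to $M$-fixed subbundles defines a map $\K_G(U)\to\K_{G/M}(U)$, $a\mapsto a^M$, which is natural and commutes with the exact sequences in (K1). If $\inf:\K_{G/M}(U)\to\K_G(U)$ denotes inflation, then $(\lambda\cdot\inf a)^M=\lambda^M\cdot a$ for $\lambda\in R(G)$.
\end{itemize}

Let $H$ be a finite abelian $p$-group and $I(H)\subset R(H)$ the augmentation ideal. The ring $R(H)/p$ is a local $\mathbb F_p$-algebra of dimension $|H|$, and its maximal ideal is the image of $I(H)$. Therefore
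\begin{equation}\label{nil}
I(H)^{|H|}\subset pR(H),\qquad I(H)^{2|H|}\subset p^2R(H).
\end{equation}

\smallskip

A tower $A_0\leftarrow A_1\leftarrow\cdots$ of abelian groups is \emph{pro-trivial} if for every $i$ the map $A_j\to A_i$ is zero for some $j>i$. A level map of towers is a \emph{pro-isomorphism} if its towers of kernels and of cokernels are pro-trivial. Pro-abelian groups form an abelian category \cite[Appendix]{am}, so the five lemma holds for pro-isomorphisms.

\section{Proofs}

Up to the end of Proposition~\ref{constr}, the pair $(P,n)$ is one of
$$(\Z_p,\,1)\qquad\text{or}\qquad\big((\Z/p)^\infty,\,2\big).$$
Accordingly, $P(k)$ denotes $\Z/p^k$ or $(\Z/p)^k$, so that $P=\varprojlim P(k)$. The second case is a version of the theorem of \cite{dw}. We include it because Theorem~\ref{T3} requires a free action and the proof is the same.

For a finite $H$-set $B$, let $\R^n[B]$ be the permutation representation on the functions $B\to\R^n$.

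\begin{lemma}\label{euler}
Let $Q\subset H\subset P(l)$ be subgroups with $|Q|\ge p^9$. Then $\R^n[H]$ contains the underlying real representation of a complex representation $W$ of $H$ such that $W^Q=0$ and $e(W)\in p^2R(H)$.
\end{lemma}

\begin{proof}
Suppose first that $P=\Z_p$. Then $H$ is cyclic of order $p^h$ with $h\ge9$. Let $L$ be a faithful character of $H$. The real regular representation contains the sum of the $L^a$ with $0<a<p^h/2$. Let $W$ be the sum of those $L^a$ for which the $p$-adic valuation $v(a)$ is at most $7$. Each of them is nontrivial on $Q$.

For a fixed $v\le7$, the number of these exponents with $v(a)=v$ is
$$\tfrac12p^{h-v}(1-1/p)\ge \tfrac14p^{h-v}.$$
For each of them, $1-L^a$ is divisible by $(1-L)^{p^v}$ in $R(H)/p$. Hence the product of the factors $1-L^a$ with $0\le v(a)\le3$ is divisible in $R(H)/p$ by $(1-L)^{p^h}=0$. The same is true of the product with $4\le v(a)\le7$. Thus $e(W)\in p^2R(H)$.

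Now let $P=(\Z/p)^\infty$. Then $\R^2[H]$ is the complex regular representation. Let $W$ be the sum of all characters that are nontrivial on $Q$. Since $Q$ is not cyclic, for every $g\in H$ some character is trivial on $g$ and nontrivial on $Q$. So the virtual character $e(W)$ vanishes at every $g$, that is, $e(W)=0$.
\end{proof}

\begin{lemma}\label{fiber}
For every $k$ there are $l>k$ and $\lambda\in R(P(l))$ with the following properties, where $M$ is the kernel of $P(l)\to P(k)$.
\begin{enumerate}
\item[(a)] $\lambda^M=1$.
\item[(b)] Let $M\subset N\subset P(l)$ be a subgroup, $E$ a finite free $N$-set, and $F=(\Sp^n)^E$ with the permutation action and the product base point. Let $\iota:F^M\to F$ be the inclusion of the $M$-fixed set. Then, for every space $V$ with trivial action, the map
$$\rK_N(V^+\wedge F)\to\rK_N(V^+\wedge F^M),\qquad a\mapsto\lambda\cdot\iota^*a,$$
is zero.
\end{enumerate}
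\end{lemma}

\begin{proof}
Put $r=2p^9|P(k)|$ and take $l$ so large that $|M|\ge2^r$. Choose characters $L_1,\dots,L_r$ of $P(l)$ such that no nonempty subproduct of them is trivial on $M$. This can be done one character at a time: after $i<r$ steps at most $2^i<|M|$ characters of $M$ are forbidden, and every character of $M$ extends to $P(l)$. Put
$$\lambda=(1-L_1)\cdots(1-L_r).$$
Expanding the product gives (a).

To prove (b), we first describe generators of $\rK_N(V^+\wedge F)$. The factor $V^+$ plays no part, and we suppress it from the notation. For a nonempty $B\subset E$ let $H_B\subset N$ be the stabilizer of $B$. Let
$$q_B:F\longrightarrow\bigwedge_{B}\Sp^n=\R^n[B]^+$$
be the projection followed by the smash quotient. It is an $H_B$-map. We claim that $\rK_N(F)$ is generated by the classes
\begin{equation}\label{gen}
\Ind_{H_B}^N\,q_B^*b,\qquad b\in\rK_{H_B}(\R^n[B]^+).
\end{equation}

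Let $F_t\subset F$ consist of the points with at most $t$ coordinates different from the base point. Then $F_t/F_{t-1}$ is the wedge of the spheres $\R^n[B]^+$ with $|B|=t$, and $q_B|_{F_t}$ is the collapse onto the summand indexed by $B$. By (K2), $\rK_N(F_t/F_{t-1})$ is the direct sum of the groups $\rK_{H_B}(\R^n[B]^+)$, with one $B$ from each $N$-orbit. The inclusion of a summand is pull-back by the collapse followed by $\Ind_{H_B}^N$.

If a class in $\rK_N(F)$ vanishes on $F_{t-1}$, its restriction to $F_t$ comes from $F_t/F_{t-1}$. It therefore agrees on $F_t$ with a sum of classes \eqref{gen}. Induction on $t$ proves the claim.

Fix $B$ and put $H=H_B$, $Q=H\cap M$. By (K3),
$$\lambda\cdot\iota^*\Ind_H^N q_B^*b=\Ind_H^N\big(\lambda|_H\cdot(q_B\iota)^*b\big).$$
We show that the right side vanishes.

\smallskip
\emph{Case 1: $|Q|<p^9$.} Then $|H|\le|Q|\,|P(k)|<r/2$. Hence $\lambda|_H\in I(H)^r\subset p^2R(H)$ by \eqref{nil}, and \eqref{p2} applies.

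\smallskip
\emph{Case 2: $|Q|\ge p^9$.} Since $B$ is a nonempty free $H$-set, Lemma~\ref{euler} gives an orthogonal decomposition $\R^n[B]=W'\oplus W$ with $W$ complex, $W^Q=0$ and $e(W)\in p^2R(H)$. The group $Q$ acts trivially on $F^M$. So the image of $q_B\iota$ consists of $Q$-fixed points and lies in $(W')^+$. By (K4) and \eqref{p2}, the inclusion $(W')^+\subset(W'\oplus W)^+$ induces zero on $\rK_H$. Hence $(q_B\iota)^*b=0$.
\end{proof}

Let $X$ be a compact free $P(k)$-space, $O\subset X$ an open set, not necessarily invariant, and $f:O\to\Sp^n$ a map. For $l\ge k$ let $P(l)$ act on $X$ through $P(k)$, and define
$$X(l)=\big\{(x,s)\in X\times(\Sp^n)^{P(l)}\ \big|\ s(g)=f(g^{-1}x)\text{ whenever }g^{-1}x\in O\big\}.$$
This set is compact because $O$ is open. It is invariant under the action
$$h(x,s)=\big(hx,\ g\mapsto s(h^{-1}g)\big).$$
The projection $\pi:X(l)\to X$ is equivariant, and each of its fibers is a point or a product of copies of $\Sp^n$. The map $(x,s)\mapsto s(e)$ extends $f\pi$ from $\pi^{-1}(O)$ to the whole of $X(l)$.

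\begin{proposition}\label{key}
There is $l>k$ such that $\pi^*\circ\inf:\K_{P(k)}(X)\to\K_{P(l)}(X(l))$ is injective.
\end{proposition}

\begin{proof}
Starting with $l_0=k$, apply Lemma~\ref{fiber} repeatedly to obtain $l_0<l_1<\cdots$. Write $G_j=P(l_j)$, let $M_j$ be the kernel of $G_{j+1}\to G_j$, and let $\lambda_j\in R(G_{j+1})$ be the element given by the lemma. Denote by $\pi_j$ the projection $X(l_j)\to X$. The space $X(l_j)$ is the $M_j$-fixed set of $X(l_{j+1})$. Its inclusion $\iota_j$ satisfies $\pi_{j+1}\iota_j=\pi_j$.

For an invariant locally closed set $U\subset X$ consider the groups
$$A_j(U)=\K_{G_j}(U),\qquad B_j(U)=\K_{G_j}(\pi_j^{-1}U).$$
We make them into towers by means of the maps
\begin{align*}
A_{j+1}(U)&\to A_j(U), & a&\mapsto(\lambda_j\cdot a)^{M_j},\\
B_{j+1}(U)&\to B_j(U), & b&\mapsto(\lambda_j\cdot\iota_j^*b)^{M_j}.
\end{align*}
The maps $\pi_j^*$ form a map of towers $A(U)\to B(U)$. By (K5), all these maps commute with the exact sequences of (K1). We claim that $A(X)\to B(X)$ is a pro-isomorphism.

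For $x\in X$ put $E(x)=\{g\in G_0\mid g^{-1}x\notin O\}$. There is a finite filtration of $X$ by closed invariant sets whose successive differences have the form $U=G_0\times V$, with $V$ locally closed in $X$ and $E(x)$ constant on $V$. Indeed, a finite cover of $X/G_0$ by evenly covered open sets gives a filtration with differences $G_0\times V$. Since $E(y)\subset E(x)$ for all $y$ near $x$, the sets $\{x\in V: |E(x)|\ge t\}$ are closed in $V$. Each of their successive differences splits into finitely many clopen parts on which $E(x)$ is constant.

By the five lemma it suffices to prove the claim with $X$ replaced by such a set $U=G_0\times V$. Let $N_j$ be the kernel of $G_j\to G_0$, and let $E_j\subset G_j$ be the preimage of the constant value of $E(x)$. Then $E_j$ is a free $N_j$-set. With $F_j=(\Sp^n)^{E_j}$ we have
$$U=G_j\times_{N_j}V,\qquad\pi_j^{-1}U=G_j\times_{N_j}(V\times F_j),$$
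and $\iota_j$ corresponds to the inclusion $F_j=F_{j+1}^{M_j}\subset F_{j+1}$. By (K2), the base point of $F_j$ gives a splitting
$$B_j(U)=A_j(U)\oplus\rK_{N_j}(V^+\wedge F_j),$$
in which $\pi_j^*$ is the inclusion of the first summand. By Lemma~\ref{fiber}(b), the map $B_{j+1}(U)\to B_j(U)$ annihilates the second summand. So the kernels of the maps $\pi_j^*$ vanish, and their cokernels form a tower with zero bonding maps. This proves the claim.

In particular, there is $j\ge1$ such that $A_j(X)\to A_0(X)$ annihilates $\ker\pi_j^*$. By Lemma~\ref{fiber}(a) and (K5), this same map sends $\inf a$ to $a$ for every $a\in A_0(X)$. Hence $\pi_j^*(\inf a)=0$ implies $a=0$, and we may take $l=l_j$.
\end{proof}

\begin{proposition}\label{constr}
The group $P$ acts freely on a compactum $X$ with $\dim X\le n$ such that $X/P$ is strongly infinite-dimensional.
\end{proposition}

\begin{proof}
List all polynomial maps $\R^\infty\to\R^{n+1}$ with rational coefficients as $\varphi_0,\varphi_1,\dots$, with repetitions allowed, so that $\varphi_i$ depends only on the first $i$ coordinates.

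We construct groups $G_i=P(k_i)$ with $k_0<k_1<\cdots$, and compact semialgebraic sets $X_i\subset\R^{a_i}$ with $a_i\ge i$. Each $X_i$ is invariant under a linear action of $G_i$, which is free on $X_i$. Let $X_0$ be a point and $k_0=0$.

Given $X_i$, let $G_i$ act trivially on $\Sp^1$. Apply Proposition~\ref{key} to the free $G_i$-space $X_i\times\Sp^1$, with
$$O=\{|\varphi_i|>1\},\qquad f=\varphi_i/|\varphi_i|.$$
Let $k_{i+1}$ be the resulting number $l$, and put
$$X_{i+1}=(X_i\times\Sp^1)(k_{i+1})\times\prod_L S\big(L^{\oplus2|G_{i+1}|}\big),$$
where $L$ runs over all characters of $G_{i+1}$. This is a compact semialgebraic set in a representation of $G_{i+1}$. The action is free because it is free on the product of the spheres. The maps $X_{i+1}\to X_i\times\Sp^1\to X_i$ are equivariant coordinate projections with nonempty connected fibers.

Write $Y_i=X_i/G_i$. By (K4), \eqref{nil} and \eqref{p2}, multiplication by the spheres $S(L^{\oplus2|G_{i+1}|})$ is injective on $\K_{G_{i+1}}$. Together with Proposition~\ref{key} and (K2), this shows that
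\begin{equation}\label{inj}
\K(Y_i\times\Sp^1)\to\K(Y_{i+1})\quad\text{is injective.}
\end{equation}

Put $X=\varprojlim X_i\subset\R^\infty$. The group $P=\varprojlim G_i$ acts continuously and freely on $X$, and $Y=X/P$ equals $\varprojlim Y_i$.

\smallskip
\emph{The dimension of $X$.} Let $A\subset X$ be closed and let $u:A\to\Sp^n$ be a map. By the Stone--Weierstrass theorem there is $i$ with $|\varphi_i-2u|<1$ on $A$. Then $|\varphi_i|>1$ on $A$, and $u$ is homotopic to the restriction of $\varphi_i/|\varphi_i|$ to $A$. The latter map extends over $X$, by means of the coordinate $s(e)$ on $X_{i+1}$. Hence $u$ extends over $X$, and $\dim X\le n$ by (D1).

\smallskip
\emph{The dimension of $Y$.} The circle factors give invariant maps, and hence maps $z_1,z_2,\dots:Y\to\Sp^1$. The first $i$ of them are already defined on $Y_i$. Write $T^i=(\Sp^1)^i$.

The group $\K(Z\times\Sp^1)$ is naturally the sum of $\K(Z)$ and a shifted copy of $\K(Z)$. So \eqref{inj} shows by induction that $\K(T^i)\to\K(Y_i)$ is injective. By (K1),
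\begin{equation}\label{inj2}
(z_1,\dots,z_r)^*:\K(T^r)\to\K(Y)\quad\text{is injective for every }r.
\end{equation}

Regard $\Sp^1$ as a subset of $\mathbb C$ and put
$$A_i=\{\operatorname{Re}z_i\le-1/2\},\qquad B_i=\{\operatorname{Re}z_i\ge1/2\}.$$
Suppose that some functions $u_i:Y\to[-1,1]$, equal to $-1$ on $A_i$ and to $1$ on $B_i$, have no common zero. By compactness, this is already true of $u_1,\dots,u_r$ for some $r$.

Let $J$ be the arc of the upper half-circle on which $|\operatorname{Re}z|\le1/2$, identified with $[-1,1]$ by $2\operatorname{Re}z$. Consider the composition
$$\theta:Y\to T^r\to J^r/\partial J^r\cong\Sp^r,$$
whose second map collapses the complement of the open cube. The collapse is injective on reduced $\K$-groups, by the splitting just used. So $\theta$ is not null-homotopic, by \eqref{inj2}.

On the other hand, over $J^r$ deform each coordinate $2\operatorname{Re}z_i$ linearly to $u_i$. These two functions agree where $z_i\in\partial J$, so this defines a homotopy of $\theta$. It ends with a map that omits the center of the cube and is therefore null-homotopic. This contradiction shows that $Y$ is strongly infinite-dimensional.
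\end{proof}

\noindent\emph{Proof of Theorem~\ref{T1}.}
Take $(P,n)=(\Z_p,1)$. We show that the space $X$ just constructed is the Menger curve.

Each $X_i$ is semialgebraic, hence triangulable \cite[\S9.2]{bcr} and locally connected. The maps $X_{i+1}\to X_i\times\Sp^1\to X_i$ are monotone surjections. It follows that the projections $X\to X_i$ and $X\to X_i\times\Sp^1$ are monotone surjections too, so preimages of connected sets under them are connected. In particular $X$ is connected, and the preimages of the connected open subsets of the $X_i$ form a base of connected sets. Thus $X$ is a nondegenerate Peano continuum, and $\dim X=1$.

Every path in $X_i\times\Sp^1$ can be lifted to $X$ with an arbitrarily small error. Indeed, subdivide it so that each piece lies in a small connected open set. The preimage of such a set is a connected open subset of $X$, hence is path connected, and we may join chosen lifts of the subdivision points inside these preimages.

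Now let $\gamma,\gamma'$ be paths in $X$, with projections $\gamma_i,\gamma_i'$ in $X_i$. Lift the paths $(\gamma_i,1)$ and $(\gamma'_i,-1)$ from $X_i\times\Sp^1$ with a small error. The lifts have disjoint images. If $i$ is large and the error is small, they are as close to $\gamma$ and $\gamma'$ as we wish. So $X$ is the Menger curve. \qed

\bigskip

We turn to Theorem~\ref{T2}. From now on $n\ge0$ is any integer, and $\Lambda$ is either $\Sp^{n+3}$ or the Eilenberg--Mac\,Lane complex $K(\Z,n+3)$. For $k\ge2$ let
$$h_k(U)=[\Sigma^kU^+,\Lambda]$$
be the abelian group of pointed homotopy classes. These functors have the following standard properties.

\begin{itemize}
\item[(H1)] For $U$ open in $W$ and $F=W\setminus U$ there is a natural exact sequence
$$\cdots\to h_{k+1}(F)\to h_k(U)\to h_k(W)\to h_k(F)\to\cdots\to h_2(F).$$
\item[(H2)] $h_k(W)=\varinjlim h_k(W_i)$ if $W$ is an increasing union of open sets $W_i$, or the inverse limit of a sequence of proper maps $W_{i+1}\to W_i$. In both cases $W^+=\varprojlim W_i^+$.
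\item[(H3)] $h_2(U)=0$ if $\dim U\le n$, by (D1).
\end{itemize}

The subscript $(q)$ denotes localization at a prime $q$.

\begin{lemma}\label{finite}
Let a finite group $C$ act on a space $W$.
\begin{enumerate}
\item[(a)] If $q$ does not divide $|C|$, then $h_2(W/C)_{(q)}\to h_2(W)_{(q)}$ is injective.
\item[(b)] If $h_2(V)_{(q)}=0$ for all locally closed $V\subset W$, then $h_2(W/C)_{(q)}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an invariant locally closed subset of $W$ \emph{elementary} if it has the form $C/H\times V$, with trivial action on $V$. The sets $\{x:|C_x|\ge t\}$ are closed, and each of their successive differences is a countable union of relatively open elementary sets. Invariant locally closed subsets of elementary sets are elementary. Consequently, a property of invariant locally closed sets holds for $W$ provided that:
\begin{itemize}
\item it holds for elementary sets;
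\item it holds for a set whenever it holds for an open invariant subset and for the complement of that subset;
\item it is preserved by increasing unions of open invariant subsets.
\end{itemize}

For (b), use the property $h_2(U/C)_{(q)}=0$. It holds for $U=C/H\times V$ because $U/C\cong V$. The other two requirements follow from (H1) and (H2).

For (a), use the property that the map
$$h_k(U/C)_{(q)}\to\big(h_k(U)_{(q)}\big)^C$$
is injective for $k\ge2$ and surjective for $k\ge3$. For an elementary set this map is the diagonal isomorphism. Taking $C$-invariants is exact on $\Z_{(q)}[C]$-modules, so (H1) gives a ladder with exact rows.

Injectivity in degree $k\ge2$ for the whole set follows from injectivity in degree $k$ for both parts and surjectivity in degree $k+1$ for the closed part. Surjectivity in degree $k\ge3$ follows from surjectivity in degree $k$ for both parts and injectivity in degree $k-1$ for the open part. Increasing unions are covered by (H2).
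\end{proof}

\noindent\emph{Proof of Theorem~\ref{T2}.}
By (D2), $\dim Z\le\dim Z/N$. So it suffices to assume that $\dim Z\le n$ and to prove that $\dim Z/N\le n$.

We first show that $h_2(U)=0$ for every locally closed $U\subset Z/N$. Let $W\subset Z$ be the preimage of $U$, and fix a prime $q$. A Sylow $q$-subgroup of $N$ is finite, so it meets some open normal subgroup $N'$ trivially. All finite continuous quotients of $N'$ then have order prime to $q$.

Let $V\subset W/N'$ be locally closed, with preimage $\widetilde V\subset W$. The space $\widetilde V$ is the inverse limit of the spaces $\widetilde V/N''$, where $N''$ runs through a base of open normal subgroups of $N'$. By Lemma~\ref{finite}(a) and (H2), the group $h_2(V)_{(q)}$ embeds in $h_2(\widetilde V)_{(q)}$, which is zero by (H3). Lemma~\ref{finite}(b), applied to the action of $N/N'$ on $W/N'$, now gives $h_2(U)_{(q)}=0$. As $q$ was arbitrary, $h_2(U)=0$.

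Take $\Lambda=\Sp^{n+3}$. We have shown that every map from a compact subset of $Z/N$ to $\Omega^2\Sp^{n+3}$ is null-homotopic. This property passes from $\Omega\Gamma$ to $\Gamma$, for any connected space $\Gamma$ of CW homotopy type. Indeed, given a map $B\to\Gamma$ with $B\subset Z/N$ compact, cover $B$ by finitely many closed sets on which the map is null-homotopic. Null-homotopies on two closed sets differ on their intersection by a map to $\Omega\Gamma$, and this map is null-homotopic. By the homotopy extension theorem, one of the null-homotopies can be changed so that they agree on the intersection. They then combine to a null-homotopy on the union, and we finish by induction.

Applying this twice, we see that all maps from compact subsets of $Z/N$ to $\Sp^{n+3}$ are null-homotopic. By Borsuk's theorem and (D1), every compact $B\subset Z/N$ has $\dim B\le n+3$.

Finally take $\Lambda=K(\Z,n+3)$, so that $h_2(U)=\check H_c^{n+1}(U;\Z)$. By (D4), every compact $B\subset Z/N$ has $\dim B\le n$. The countable sum theorem completes the proof. \qed

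\bigskip

\noindent\emph{Proof of Corollary~\ref{C1}.}
More generally, suppose that $G$ contains the group $P$ of one of the two pairs $(P,n)$ considered above. Let $X_P$ be the $P$-space of Proposition~\ref{constr}, and put $X=G\times_PX_P$.

The action of $G$ on $X$ is free. It is proper because $X$ maps equivariantly to $G/P$ and $P$ is compact. The orbit space is $X_P/P$. The map $X\to G/P$ is perfect with fibers homeomorphic to $X_P$, and $\dim G/P=\dim G$ by \cite{skl}. So $\dim X\le\dim G+n$ by (D2). For $P=\Z_p$ we have $n=1$. \qed

\bigskip

\noindent\emph{Proof of Theorem~\ref{T3}.}
Each of (2) and (3) clearly implies (4).

\smallskip
(4)$\Rightarrow$(1). Suppose that $G$ contains an infinite pro-$p$ group. By Zelmanov's theorem \cite{zel}, every infinite compact group has an infinite abelian subgroup. So $G$ contains an infinite abelian pro-$p$ group $A$.

If $A$ has an element of infinite order, then it contains $\Z_p$. Otherwise $A$ has finite exponent, by the Baire theorem. The subgroup $\{a\in A\mid a^p=e\}$ is then infinite, and hence isomorphic to $(\Z/p)^\infty$. In both cases the preceding proof gives a finite-dimensional free proper $G$-space with an infinite-dimensional orbit space.

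\smallskip
(1)$\Rightarrow$(2) and (3). Since $G$ is finite-dimensional, it has an open subgroup $G_1$ with a compact totally disconnected normal subgroup $N$ such that $G_1/N$ is a Lie group of dimension $\dim G$ \cite[Ch.~IV]{mz}. By (1), the Sylow subgroups of $N$ are finite. Theorem~\ref{T2} gives
$$\dim X/N=\dim X.$$
The natural map $X/G_1\to X/G$ is an open surjection with countable fibers, so by (D3)
$$\dim X/G_1=\dim X/G.$$

The Lie group $G_1/N$ acts properly on $X/N$, with orbit space $X/G_1$. By the slice theorem \cite{pal61}, $X/G_1$ is covered by open sets of the form $S/H$, where $S\subset X/N$ is a slice and $H$ is a compact Lie group. Hence $\dim X/G_1\le\dim X/N$ by (D5), which proves (3).

If $G$ acts freely on $X$, then $G_1/N$ acts freely on $X/N$, and $X/N\to X/G_1$ is a locally trivial principal bundle. By (D5),
$$\dim X/N=\dim X/G_1+\dim G,$$
which proves (2). \qed

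\end{document}
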